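\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\renewcommand{\thesubsection}{\arabic{subsection}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\CC{{\mathcal C}}
\def\EE{{\mathcal E}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\TT{{\mathcal T}}
\def\UU{{\mathcal U}}
\def\id{{\mathrm{id}}}
\def\Fol{{\mathrm{Fol}}}
\def\Diff{{\mathrm{Diff}}}
\def\eps{\varepsilon}

\begin{document}
\title{On the path components of the space\\ of codimension-one foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $M$ be a closed connected manifold. For $2\le r\le\infty$, let $\Fol^r(M)$ be the space of cooriented codimension-one foliations of $M$, regarded as integrable hyperplane fields of class $\CC^r$. By a theorem of W.~Thurston \cite{Th}, every homotopy class of hyperplane fields contains a smooth foliation. This article deals with the corresponding uniqueness question, which goes back to H.~B.~Lawson \cite[Problem~3]{Law}: are two foliations with homotopic tangent fields always joined by a path of foliations?

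In higher codimension, rigid secondary classes provide counterexamples (see S.~Hurder \cite{Hu}). In codimension one there is no such class and, to our knowledge, no counterexample was known. The results in dimension $3$ point the other way. After work of A.~Larcanch\'e \cite{Lar}, H.~Eynard-Bontemps \cite{Ey2} proved that, on an oriented $3$-manifold, the foliations in a given homotopy class form a connected set with a dense path component. (The obstructions of J.~Bowden \cite{Bo} and T.~Vogel \cite{Vo} concern paths of \emph{taut} foliations.) The delicate point there is the holonomy near compact leaves. It consists of commuting diffeomorphisms of an interval \cite{BE}, and so it involves the irregular centralizers found by F.~Sergeraert \cite{Se} and H.~Eynard \cite{Ey1}. We show that, in higher dimensions, this holonomy is a true obstruction, on every manifold and in every homotopy class.

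We say that two $\CC^2$ foliations are in the same \emph{deformation class} if they are joined by a path of $\CC^2$ foliations which is continuous for the $\CC^1$ topology on hyperplane fields.

\begin{theorem}\label{t:main}
Let $M$ be a closed connected manifold of dimension at least $5$ and $\xi$ a cooriented hyperplane field on $M$. There is a Cantor set of smooth foliations homotopic to $\xi$ which meets each deformation class in an at most countable set. In particular, for $2\le r\le\infty$, the homotopy class of $\xi$ contains continuum many path components of $\Fol^r(M)$.
\end{theorem}

This applies to all closed manifolds of odd dimension at least $5$, for instance to the sphere $S^5$. The foliations are told apart by a new invariant. Call \emph{tail} the class of a sequence of integers modulo the deletion of finitely many initial terms. For $\omega\in\{0,1\}^\N$, set $n_k(\omega)=10+2k+\omega_k$. The tail of $(n_k(\omega))_k$ determines $\omega$ up to finitely many terms, so Theorem~\ref{t:main} is a consequence of the next statement.

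\begin{proposition}\label{p:main}
To every $\CC^2$ foliation $\FF$ of a closed connected manifold one can associate an at most countable set $\TT(\FF)$ of tails, in such a way that:
\begin{enumerate}
\item $\TT(\FF)$ depends only on the deformation class of $\FF$;
\item for $M$ and $\xi$ as in Theorem~\ref{t:main}, there is a continuous injective family of smooth foliations $\FF_\omega$, $\omega\in\{0,1\}^\N$, homotopic to $\xi$ and such that $\TT(\FF_\omega)$ contains the tail of $(n_k(\omega))_k$.
\end{enumerate}
\end{proposition}

One may wonder whether Haefliger's classifying space accounts for this phenomenon. It does not: Theorem~\ref{t:concordant}, in the last section, shows that in dimension at least $6$ the foliations can all be taken concordant to a given one. We also obtain there a finitely presented group whose space of smooth actions on the interval has continuum many connected components (Theorem~\ref{t:actions}). Our method does not settle dimension $4$, and it does not decide whether the $\FF_\omega$ lie in one \emph{connected} component of $\Fol^\infty(M)$.

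\section*{Proof of the proposition}

\subsection{Overview}

Relations in a group can prescribe the derivative of an element at a fixed point, as in the work of Bonatti, Monteverde, Navas and Rivas on solvable groups \cite{BMNR}. Calegari \cite{Ca} used finite presentations in a similar spirit to constrain rotation numbers. We need a single finite presentation which freezes infinitely many different derivatives, for actions \emph{arbitrarily close to the trivial one}.

The configuration which achieves this will be called a \emph{lock}. It consists of intervals $Z_0,\dots,Z_N$, each sent to the next by an element $t$. On each of them, an element $a$ is a homothety of ratio $\lambda$ and an element $b$ is a translation. A further translation $c$ equals $b$ on $Z_0$ and is halved from each interval to the next. A relation on $Z_N$ then gives $(1-\lambda)^2=2^{-N}$. The integer $N$ does not appear in the presentation, but it cannot jump during a deformation. To impose relations on prescribed intervals only, we use the smallness of centralizers: a word which commutes with two suitable contractions is the identity on their basins.

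Next we place infinitely many locks on an interval, accumulating on one point. Smoothness at that point comes from the hierarchy of scales $2^{-n^2}$, $2^{-n^3}$, $2^{-n^4}$, which we borrow from \cite{Se,Ey1}. The locks belong alternately to two copies of the group, so that each one confines its neighbours. Finally, we realize this action as the holonomy near a compact leaf which separates $M$. Such leaves have bounded volume, and hence cannot degenerate along a path of foliations. We deduce that a path loses only finitely many locks of the sequence.

\subsection{Notations and toolbox}

Diffeomorphisms of $\R$ are increasing and of class $\CC^2$, and words are composed from right to left. Given a finite presentation, an \emph{assignment} attaches a diffeomorphism of $\R$ to each generator, and hence to each word. We write words and their images with the same symbols. An assignment is a \emph{local action} on an open interval $U$ if each defining relation holds at every point of $U$. Assignments carry the topology of $\CC^1$ convergence on compact sets.

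We use two classical facts about a $\CC^2$ diffeomorphism $h$ of $\R$ which commutes with the unit translation and has irrational translation number. By Denjoy's theorem, a homeomorphism commuting with the unit translation conjugates $h$ to a translation. By a theorem of Herman \cite[Chapter~VII]{He}, there are integers $k_l\to\infty$ and $k'_l$ such that $h^{k_l}-k'_l$ tends to the identity in the $\CC^1$ topology. We also need a form of Kopell's lemma \cite{Ko} and an elementary remark.

\begin{lemma}\label{l:kopell}
Let $e$ and $R$ be diffeomorphisms with $Re=eR$ on a segment $V$. Assume that $e$ maps $V$ into its interior and has a unique fixed point $v$ in $V$, with $De(v)<1$. If $R$ fixes a point $z\in V\setminus\{v\}$, then $R=\id$ on $V$.
\end{lemma}

\begin{proof}
The map $R$ fixes the points $e^k(z)$, which tend to $v$, so $R(v)=v$ and $DR(v)=1$. In a $\CC^1$ chart linearizing $e$ at $v$ \cite{St}, the map $R$ commutes with a linear contraction, so it is linear and thus equal to the identity near $v$. For $x\in V$ and large $k$, we get $e^kR(x)=Re^k(x)=e^k(x)$.
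\end{proof}

\begin{lemma}\label{l:periods}
Let $\alpha/\beta$ be irrational and let $H$ be a continuous function on a segment of length at least $|\alpha|+|\beta|$. Assume that $H(x+\alpha)=H(x)$ and $H(x+\beta)=AH(x)+B$ wherever this makes sense, with $A>0$. Then $H$ is constant.
\end{lemma}

\begin{proof}
The $\alpha$-periodic extension of $H$ satisfies both identities on $\R$. If it were not constant, comparing maxima and minima would give $A=1$ and $B=0$, and its periods would be dense.
\end{proof}

\subsection{The group and its model actions}\label{ss:model}

For an integer $n\ge10$, set
\[
 m=n^3,\quad N=2n^4+1,\quad \eta=2^{-m},\quad \eps=2^{-N/2},\quad
 \lambda=1-\eps,\quad P=2\eta/\eps .
\]
Note that $\eps$ is a nonzero rational multiple of $\sqrt2$. We will need the sets
\[
 S_0=\{0\},\quad S_1=\{m\},\quad S_2=\{N\},\quad S_3=\{0,\dots,N\}.
\]

We now define a group $G$, which does not depend on $n$. It has sixteen generators: a \emph{shift} $s$, eight \emph{markers} $u_\nu^\pm$ with $0\le\nu\le3$, and seven \emph{letters} $a,b,c,d_+,d_-,g,p$. The relations are designed so that the letters imitate the following maps, which we call their \emph{models at site $j$}:
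\begin{gather*}
 a(y)=\lambda y,\qquad b(y)=y+\eps,\qquad c(y)=y+2^{-j}\eps,\qquad
 d_\pm(y)=(1-\eta)y\pm\eta,\\
 g(y)=P+(1-2\eps)(y-P),\qquad p(y)=\frac{Py}{P-y}.
\end{gather*}
The role of $d_\pm$ is to shrink supports. That of $g$ is to make rigid the parabolic map $p$, which is used in Subsection~\ref{ss:chains}. Introduce the words
\begin{gather*}
 t=s^{20},\qquad a_\pm=b^{\pm1}a,\qquad b_1=aba^{-1},\qquad b_2=ab_1a^{-1},\\
 f=d_+d_-^{-1}a,\qquad \bar f=pfp^{-1},\qquad \bar g=pgp^{-1},\qquad
 e_\nu^\pm=d_\pm u_\nu^\pm d_\pm^{-1},
\end{gather*}
and the lists
\[
 \cA=\{a,d_+,d_-,f,g,\bar f,\bar g\},\qquad
 \cB=\{b,c\}\cup\{wbw^{-1},\ wb_1w^{-1} : w\in\cA\}.
\]
For the models, $a_\pm$ and $d_\pm$ are homotheties centred at $\pm1$, while $f(y)=\lambda y+2\eta$ and $g$ are homotheties centred at $P$. Since $p(y)+P=P^2/(P-y)$, the maps $\bar f$ and $\bar g$ are homotheties centred at $-P$, with ratios inverse to those of $f$ and $g$. So the elements of $\cA$ are affine and those of $\cB$ are translations.

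Let $\EE_3$ be the system made of the two equations $u_3^\pm=a_\pm$ and of
\begin{gather}
 ww'=w'w\qquad(w,w'\in\cB),\label{e:comm}\\
 tw=wt\quad(w\ne c\text{ a letter}),\qquad tc=c^2t,\qquad
 s^{\pm1}a=a_\pm s^{\pm1},\label{e:shift}\\
 a_\pm d_\pm=d_\pm a_\pm,\qquad d_+bd_+^{-1}=d_-bd_-^{-1},\label{e:d}\\
 fg=gf,\qquad gbg^{-1}=b^{-1}b_1^2,\label{e:g}\\
 \bar ffb=b\bar ff,\qquad p\,(apa^{-1})=(apa^{-1})\,p.\label{e:p}
\end{gather}
For $\nu=0,1,2$, let $\EE_\nu$ consist of the two equations $u_\nu^\pm=a_\pm$ and of, respectively,
\begin{equation}\label{e:ends}
 c=b,\qquad c=b\,d_+b^{-1}d_+^{-1},\qquad c=b\,b_1^{-2}b_2 .
\end{equation}
\emph{The defining relations of $G$ are the following: for each $\nu$ and each equation $w=w'$ of $\EE_\nu$, the word $w^{-1}w'$ commutes with $e_\nu^+$ and with $e_\nu^-$.}

For each $n$, we construct an action $\rho_n$ of $G$ on $\R$. Fix a smooth function $\chi\colon\R\to[0,1]$, equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. Let $\delta=2^{-n^2}$, let $o_n$ be the midpoint of $[2^{-n-1},2^{-n}]$, and set
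\[
 s(x)=x+\delta\,\chi\bigl(2^{n+5}(x-o_n)\bigr).
\]
For $0\le j\le N+1$, \emph{site $j$} is the interval $|y|\le5$ for the coordinate $y$ defined by $x=o_n+\delta(20j+y)$. On an interval containing all the sites, $s$ is the map $y\mapsto y+1$. A letter whose model at site $j$ is $w$ acts on that site by $y\mapsto y+\chi(y)(w(y)-y)$, and it acts trivially outside the sites. The marker $u_\nu^\pm$ acts by $y\mapsto y+\chi_\eta(y)(a_\pm(y)-y)$ on the sites $j\in S_\nu$, and trivially elsewhere. Here $\chi_\eta$ is supported in $[-2,2]$, equals $1$ on $I=[-2+\eta/2,\,2-\eta/2]$, and has $r$-th derivative $O(\eta^{-r})$.

The letters move $y$ by at most $6\eta$. A direct computation with the models therefore shows that $\EE_\nu$ holds on the interval $I$ of each site $j\in S_\nu$. For \eqref{e:ends}, this is because $2^{-m}=\eta$ and $2^{-N}=(1-\lambda)^2$. The support of $e_\nu^\pm$ lies in the union of these intervals, since $d_\pm([-2,2])\subset I$. Hence the defining relations hold, and $\rho_n$ is an action supported in $(2^{-n-1},2^{-n})$. The $\CC^r$ distances to the identity of the shift, the letters and the markers are respectively
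\begin{equation}\label{e:small}
 O(\delta\,2^{nr}),\qquad O(\eta\,\delta^{-r}),\qquad O\bigl(\eps\,(\eta\delta)^{-r}\bigr).
\end{equation}
For each fixed $r$, they tend to $0$ as $n\to\infty$.

\subsection{Locks}

Consider an assignment for $G$ and a point $q$ with $s(q)>q$. Set
\[
 Z=[s^{-1}(q),s(q)],\qquad Z_j=t^j(Z),\qquad \Sigma=[s^{-1}(q),st^N(q)].
\]
We say that $q$ is (the base point of) a \emph{lock of index $n$}, with \emph{span} $\Sigma$, if:
\begin{itemize}
\item[(L1)] for each $\nu$ and each $j\in S_\nu$, the equations $\EE_\nu$ hold on $Z_j$;
\item[(L2)] there is an increasing homeomorphism $Z\to[-1,1]$, sending $q$ to $0$, with the following property. In this \emph{chart}, for every letter $w$ and $0\le j\le N$, the map $t^{-j}wt^j$ agrees with the model of $w$ at site $j$ at all points which this model sends into $[-1,1]$.
\end{itemize}
For instance, $o_n$ is a lock of index $n$ for $\rho_n$. The key lemma replaces (L2) by finitely many inequalities. Let $K=\lfloor2/\eps\rfloor$, $\kappa=\lfloor K/200\rfloor$ and $x_i=b^is^{-1}(q)$. The inequalities are
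\begin{equation}\label{e:ineq}
 x_K\le s(q)\le x_{K+1},\qquad x_{i-\kappa}\le w^{\pm1}(x_i)\le x_{i+\kappa},
\end{equation}
for all letters $w\ne c$ and $\kappa\le i\le K-\kappa$. A lock satisfies them \emph{strictly}, because $2/\eps$ is not an integer and $\eta$ is much smaller than $\kappa\eps$.

\begin{lemma}\label{l:rigid}
If $s(q)>q$, $a(q)=q$, and \textup{(L1)} and \eqref{e:ineq} hold, then $q$ is a lock of index $n$. Moreover, suppose that a word $w$ fixes $z\in Z$ and is, in the chart, affine of slope $\mu$ on a neighbourhood of $z$ in $Z$. Then $Dw(z)=\mu$. In particular $Da(q)=\lambda$.
\end{lemma}

\begin{proof}
By \eqref{e:ineq}, we have $b(x)>x$ on $Z$. By \eqref{e:shift}, we have $t^{-j}wt^j=w$ on $Z$ for every letter $w\neq c$. Set $c_j=t^{-j}ct^j$. On $Z$ we have $c_0=b$ and $c_j=c_{j+1}^2$, so $x<c_j(x)\le b(x)$. In this proof, the entry $c$ of $\cB$ stands for all the $c_j$.

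Let $C=[x_{\lfloor K/3\rfloor},x_{\lfloor2K/3\rfloor}]$. By \eqref{e:ineq}, any product of at most $30$ maps, taken among the $c_j$ and the other letters and their inverses, sends $C$ into $Z$. Each side of \eqref{e:comm} and of \eqref{e:d}--\eqref{e:ends} has at most $26$ letters. So those of these equations which hold on $Z_j$ also hold on $C$, with $c_j$ in place of $c$, and all intermediate points lie in $Z$.

For such a product $w$, the set $Z_w=Z\cap w^{-1}(Z)$ is a segment containing $C$. Each endpoint of $Z_w$ is, or is sent by $w$ to, the corresponding endpoint of $Z$. Therefore:
\begin{itemize}
\item[($*$)] if $w$ agrees on $Z_w$ with a strictly increasing function $\hat w$ defined on $Z$, then $Z_w=\{x\in Z:\hat w(x)\in Z\}$.
\end{itemize}

\emph{Step 1: translations.} Choose a $\CC^2$ coordinate on $Z$ in which $b(x)=x+1$ on $Z_b$. Each $w\in\cB$ commutes with $b$, so its restriction to $Z_w$ extends uniquely to a $\CC^2$ diffeomorphism $\hat w$ of $\R$ commuting with the unit translation. An identity between such extensions holds on $\R$ as soon as it holds on $C$. So they all commute with $\hat b_1$, and
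\[
 \hat c_0=\hat b,\qquad \hat c_j=\hat c_{j+1}^{\,2},\qquad
 \hat c_N=\hat b\,\hat b_1^{-2}\,\hat b_2 .
\]
Let $\theta$ be the translation number of $\hat b_1$. Since $ab=b_1a$, the restriction of $a$ to $Z_a$ extends to a continuous map $\hat a\colon\R\to\R$ with $\hat a(x+1)=\hat b_1\hat a(x)$. Thus $\hat a(x)-\theta x$ is bounded. The maps $\hat a\hat b_1$ and $\hat b_2\hat a$ agree on $C$ and both satisfy $F(x+1)=\hat b_1F(x)$, so they are equal. Then $\hat a\hat b_1^k=\hat b_2^k\hat a$ for all $k$, and $\hat b_2$ has translation number $\theta^2$. Translation numbers of commuting maps add up, so
\[
 2^{-N}=1-2\theta+\theta^2 .
\]
Hence $\theta=1\pm\eps$ is irrational. By Denjoy's theorem, a continuous change of coordinate makes $\hat b$ and $\hat b_1$ translations. They generate a dense group, so all the $\hat w$ become translations. After an affine normalization, we have $Z=[-1,1]$, $\hat b(y)=y+\beta$ and $\hat b_1(y)=y+\theta\beta$, with $\beta>0$. This is our chart.

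\emph{Step 2: affine maps.} Let $w\in\cA$. The words $wbw^{-1}$ and $wb_1w^{-1}$ belong to $\cB$. Using ($*$), we see that $w(y+\beta)-w(y)$ and $w(y+\theta\beta)-w(y)$ are constant as long as the arguments lie in $Z_w$. Lemma~\ref{l:periods}, applied to $w$ minus a linear function, shows that $w$ is affine on $Z_w$.

By \eqref{e:shift}, $a_\pm$ fixes $s^{\pm1}(q)=\pm1$, that is, $a(\pm1)=\pm(1-\beta)$. So $a(y)=(1-\beta)y$ and $q=0$. The slope of $a$ is also $\theta$, whence $\theta=\lambda$ and $\beta=\eps$. Thus $a$, $b$ and the $c_j$ agree with their models. By \eqref{e:d}, the affine maps $d_\pm$ fix $\pm1$ and have the same slope. This slope is $1-\eta$ by the second equation of \eqref{e:ends}, which holds for $c_m$. So $f$ agrees with its model, and then so does $g$, by \eqref{e:g}.

\emph{Step 3: the parabolic map.} The affine maps $\bar f$ and $\bar g$ commute, and $\bar f$ has slope $1/\lambda$ by \eqref{e:p}. So they have a common fixed point $Q\in\R$. On $Z_p$, consider
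\[
 H(y)=(p(y)-Q)(P-y).
\]
Wherever the arguments lie in $Z_p$, we have $H\circ f=H$ and $H\circ g=AH$ for some $A>0$. In the variable $\log(P-y)$, the maps $f$ and $g$ are the translations by $\log(1-\eps)$ and $\log(1-2\eps)$, and $Z_p\supset C$ is much longer than these. Their ratio is irrational. Indeed, an equality $(1-\eps)^k=(1-2\eps)^l$ with $k,l\ge1$ forces $k>2l$, while its conjugate $(1+\eps)^k=(1+2\eps)^l$ in $\Q(\sqrt2)$ forces $k<2l$.

By Lemma~\ref{l:periods}, $H$ is constant, so $p$ is a M\"obius map with pole $P$ on $Z_p$. By \eqref{e:p}, this map commutes with its conjugate by $a$. Commuting nontrivial elements of $\mathrm{PSL}_2(\R)$ have the same fixed points in the Riemann sphere. So the fixed set of $p$ is finite, invariant under $y\mapsto\lambda y$, and does not contain $\infty$. It is thus $\{0\}$, and $p(y)=Py/(P-y)$. In view of ($*$), this proves (L2).

\emph{Step 4: derivatives.} Return to the $\CC^2$ coordinate of Step 1. By Herman's theorem, the group $\langle\hat b,\hat b_1\rangle$ contains nontrivial elements $h_l$ tending to the identity in the $\CC^1$ topology. Inverting them if necessary, we may assume that they move $z$ into $Z$. For each fixed $i$, the ratio $(h_l^i(z)-z)/(h_l(z)-z)$ tends to $i$. In the chart, $h_l$ is a small translation, so $w(h_l^i(z))$ lies between $h_l^{\lfloor\mu i\rfloor}(z)$ and $h_l^{\lfloor\mu i\rfloor+1}(z)$ for large $l$. Hence $|Dw(z)-\mu|\le1/i$ for every $i\ge1$.
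\end{proof}

Since $Da(q)=\lambda$, the base point of a lock determines its index. Moreover, an assignment has at most countably many locks, because hyperbolic fixed points are isolated.

\begin{lemma}\label{l:closed}
Let $q_k$ be a lock of index $n$ for an assignment $\sigma_k$. If $\sigma_k$ converges to an assignment $\sigma$ and $q_k\to q$, then $q$ is a lock of index $n$ for $\sigma$.
\end{lemma}

\begin{proof}
In the limit, $a(q)=q$, $Da(q)=\lambda$ and $s(q)\ge q$. Suppose that $s(q)=q$. Then $q_k$ and $\sigma_k(t)(q_k)$ are distinct fixed points of $\sigma_k(a)$ which both tend to $q$. This gives $Da(q)=1$, a contradiction. So $s(q)>q$. Conditions (L1) and \eqref{e:ineq} pass to the limit, and Lemma~\ref{l:rigid} applies.
\end{proof}

The relations of $G$ have not been used so far. They make locks stable.

\begin{lemma}\label{l:open}
Let $\sigma$ be a local action of $G$ on $U$ and $q$ a lock of index $n$ with span in $U$. For every local action $\tilde\sigma$ on $U$ close enough to $\sigma$, the unique fixed point $\tilde q$ of $\tilde\sigma(a)$ near $q$ is a lock of index $n$.
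\end{lemma}

\begin{proof}
The strict inequalities $s(q)>q$ and \eqref{e:ineq} persist. By Lemma~\ref{l:rigid}, it suffices to prove the following: for $j\in S_\nu$ and each equation $w=w'$ of $\EE_\nu$, the word $R=w^{-1}w'$ acts under $\tilde\sigma$ as the identity on a fixed neighbourhood of $Z_j$.

We first look at $\sigma$, and name the points of $Z_j$ by means of the chart. Since $u_\nu^\pm=a_\pm$ and $d_\pm a_\pm=a_\pm d_\pm$ on $Z_j$, the map $e^\pm=e^\pm_\nu$ agrees with $a_\pm$ on $d_\pm(Z_j)$. That is,
\[
 e^-(y)=\lambda y-\eps\ \text{ on }[-1,1-2\eta],\qquad
 e^+(y)=\lambda y+\eps\ \text{ on }[-1+2\eta,1].
\]
By Lemma~\ref{l:rigid}, $e^\pm$ has derivative $\lambda$ at its fixed point $\pm1$, and $e^-e^+$ has derivative $\lambda^2$ at its fixed point $z=-\eps/(1+\lambda)$. Let $V^-\subset U$ be the segment $[-1,1/2]$ slightly extended to the left, and $V^+\subset U$ the segment $[-1/2,1]$ slightly extended to the right. Then $e^\pm$ maps $V^\pm$ into its interior and has a unique fixed point there, which is hyperbolic and differs from $z$.

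These properties persist for $\tilde\sigma$. Also, $\tilde\sigma(e^-e^+)$ has a unique fixed point $\tilde z$ in a fixed small neighbourhood of $z$. By the defining relations, $\tilde\sigma(R)(\tilde z)$ is fixed by $\tilde\sigma(e^-e^+)$. It is close to $\sigma(R)(z)=z$, so it equals $\tilde z$. Lemma~\ref{l:kopell} now shows that $\tilde\sigma(R)=\id$ on $V^-$ and on $V^+$.
\end{proof}

\subsection{Chains of locks}\label{ss:chains}

Let $X_1$ and $X_2$ be two copies of the generating set of $G$, and let $X_0$ be a further finite set. For $i=1,2$, write $s_i$ and $p_i$ for the copies of $s$ and $p$ in $X_i$, and set $p_i^\pm=s_i^{\pm1}p_is_i^{\mp1}$. Let $\Gamma$ be the group generated by $X_0\sqcup X_1\sqcup X_2$, subject to the relations of both copies of $G$ and to the four relations
\begin{equation}\label{e:block}
 (p_i^\pm)^k=\prod_{l=1}^k\gamma_l\,p_i^\pm\,\gamma_l^{-1},
\end{equation}
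where $\gamma_1,\dots,\gamma_k$ are all the generators outside $X_i$. The number of relations does not depend on $X_0$. We choose $X_0$, nonempty, so that \emph{there is exactly one more generator than there are relations}.

Given a local action of $\Gamma$ on $U$, a \emph{lock of type $i$} is a lock for the $i$-th copy of $G$ whose span lies in $U$ and has both endpoints fixed by all generators outside $X_i$. From now on, locks for $\Gamma$ always have a type, and we denote them by their spans. Locks of different types are disjoint. Indeed, $s_i$ has no fixed point in a span of type $i$, and it fixes the endpoints of the spans of the other type.

\begin{lemma}\label{l:typed}
Lemma~\ref{l:open} holds for locks of type $i$ of local actions of $\Gamma$ on $U$. So does Lemma~\ref{l:closed}, provided that the spans stay in a compact subset of $U$.
\end{lemma}

\begin{proof}
The condition on endpoints is closed, so we only have to show that it is open. Let $y$ be an endpoint of the span for $\sigma$, and $\tilde y$ the corresponding endpoint for a nearby local action $\tilde\sigma$. Write $\pi=\tilde\sigma(p_i^-)$ or $\pi=\tilde\sigma(p_i^+)$, according to whether $y$ is the left or the right endpoint. The model of $p$ lies strictly above the identity on $[-1,1]\setminus\{0\}$. By Lemma~\ref{l:open}, there is therefore a neighbourhood of $y$, independent of $\tilde\sigma$, on which $\pi\ge\id$, with equality only at $\tilde y$.

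Each $\gamma_l$ fixes $y$ under $\sigma$. So, under $\tilde\sigma$, each factor on the right of \eqref{e:block} is $\ge\id$ on a fixed neighbourhood of $y$, and the successive images of $\tilde y$ stay in that neighbourhood. The product fixes $\tilde y$, so every factor does. This means that $\pi$ fixes $\tilde\sigma(\gamma_l)^{-1}(\tilde y)$, and this point must then be $\tilde y$.
\end{proof}

A \emph{chain} is an infinite sequence of locks $\Sigma_1>\Sigma_2>\cdots$, of alternating types and contained in a compact subset of $U$, such that no lock has its base point strictly between those of two consecutive terms. Its \emph{tail} is the tail of its sequence of indices.

A chain is determined by its first term, so a local action has at most countably many chains. The spans of a chain converge to a point. This point is fixed by every generator, since each generator fixes the endpoints of infinitely many spans. The tails of the chains converging to a given fixed point depend only on the conjugacy class of the germ of the action there.

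\begin{lemma}\label{l:chain}
Let $\sigma_\tau$ be a continuous family of local actions of $\Gamma$ on $U$, where $\tau$ ranges over a segment $T$, and let $J=[y_-,y_+]\subset U$. Assume that there are generators $\gamma_\pm$ with $\sigma_\tau(\gamma_\pm)(y_\pm)\ne y_\pm$ for all $\tau$. Then the set of tails of the chains of $\sigma_\tau$ contained in $J$ does not depend on $\tau$.
\end{lemma}

\begin{proof}
Choose types $i_\pm$ with $\gamma_\pm\notin X_{i_\pm}$. Then $y_\pm$ is never an endpoint of a lock of type $i_\pm$. Consider, at some time $\tau_0$, a finite alternating family $\Sigma_1>\dots>\Sigma_l$ in $J$, with $\Sigma_1$ of type $i_+$ and $\Sigma_l$ of type $i_-$. We claim that it has a unique continuation over the whole of $T$, which stays in $J$ and keeps the same order and indices.

Local existence is Lemma~\ref{l:typed}. Uniqueness holds on any interval of times because base points are hyperbolic fixed points. As long as the continuation exists, consecutive locks remain disjoint, the right endpoint of $\Sigma_1$ cannot reach $y_+$, and the left endpoint of $\Sigma_l$ cannot reach $y_-$. So the family stays ordered and inside $J$. At an end of its interval of existence, a subsequence converges to a family of locks, by Lemma~\ref{l:typed}. By uniqueness, the local continuation of this limit extends ours. This proves the claim.

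Now let $(\Sigma_k)$ be a chain in $J$ at time $\tau_0$. Dropping one term if necessary, assume that $\Sigma_1$ has type $i_+$. Applying the claim to long initial segments, we get a decreasing alternating sequence $\Sigma_k(\tau)$ in $J$, with the same indices, for every $\tau$. It remains to see that $(\Sigma_k(\tau))_{k\ge2}$ is a chain.

Suppose that a lock $\Sigma$ of $\sigma_\tau$ has its base point strictly between those of $\Sigma_{k+1}(\tau)$ and $\Sigma_k(\tau)$, with $k\ge2$. It has the type of $\Sigma_l$ for some $l\in\{k,k+1\}$, so it lies between $\Sigma_{l+1}(\tau)$ and $\Sigma_{l-1}(\tau)$. Substitute it for $\Sigma_l(\tau)$ in a long initial segment, and use the claim to go back to time $\tau_0$. We obtain a lock between $\Sigma_{l+1}$ and $\Sigma_{l-1}$, which can only be $\Sigma_l$. Uniqueness then gives $\Sigma=\Sigma_l(\tau)$, a contradiction.
\end{proof}

For $\omega\in\{0,1\}^\N$, define an action $\rho_\omega$ of $\Gamma$ on $\R$ as follows. For $n=n_k(\omega)$, let the first or the second copy of $G$, according to the parity of $k$, act on $[2^{-n-1},2^{-n}]$ by $\rho_n$. In all other cases, the generators act trivially. Generators from different sets $X_i$ commute, so \eqref{e:block} holds. By \eqref{e:small}, the action $\rho_\omega$ is smooth, is supported in $[0,1]$, and depends continuously on $\omega$ in the $\CC^\infty$ topology.

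The only hyperbolic fixed points of $\rho_n(a)$ are the centres of the sites, and $c=b$ only at the centre of site $0$. So the locks of $\rho_\omega$ are exactly the points $o_{n_k(\omega)}$. \emph{They form a chain converging to $0$, with indices $n_k(\omega)$.}

\subsection{The invariant}

A \emph{separating leaf} of a foliation $\FF$ of $M$ is a compact leaf $L$ such that $M\setminus L$ is disconnected. Composing the holonomy of $L$ with an epimorphism $\alpha\colon\Gamma\to\pi_1(L)$ gives a germ of action of $\Gamma$ at a fixed point, on a positively oriented transversal. We define $\TT(\FF)$ as \emph{the set of tails of the chains converging to this point, for all separating leaves $L$ and all epimorphisms $\alpha$}.

The next lemma is a version, for a varying foliation, of Haefliger's theorem on limits of compact leaves \cite{Ha}. It rests on the classical volume bound for separating leaves.

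\begin{lemma}\label{l:compact}
Let $\FF_k\to\FF$ in the $\CC^1$ topology, let $L_k$ be a separating leaf of $\FF_k$, and let $Y$ be a smooth vector field positively transverse to $\FF$. Along a subsequence, $L_k$ converges to a separating leaf $L$ of $\FF$ and is a graph over $L$ along short orbits of $Y$.
\end{lemma}

\begin{proof}
Fix a Riemannian metric. The field $Y$ is uniformly transverse to $L_k$ and crosses it from one side to the other. So the volume of $L_k$ is at most a constant times the flux of $Y$ through $L_k$, and this flux is at most $\int_M|\operatorname{div}Y|$.

Fix a finite cover of $M$ by flow boxes of $\FF$, each relatively compact in a larger one. For large $k$, the plaques of $\FF_k$ meeting a box are nearly horizontal graphs, with volume bounded below. So $L_k$ contains a bounded number of them. A Hausdorff limit $L$ of the $L_k$ is therefore compact, connected, saturated by $\FF$, and covered by finitely many plaques. It is thus a compact leaf.

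For large $k$, the leaf $L_k$ lies in a thin tubular neighbourhood of $L$ fibred by orbits of $Y$, and it is transverse to the fibres. So it is a connected finite cover of $L$. The fibres being ordered, it is a graph. In particular $L$ is isotopic to $L_k$, and hence separating.
\end{proof}

\begin{proof}[Proof of the countability of $\TT(\FF)$ and of assertion 1]
Fix a foliation $\FF_0$ and a smooth vector field $Y$ positively transverse to it. Let $L$ be a separating leaf of a foliation transverse to $Y$. An orbit of $Y$ crosses $L$ at most once. So the flow identifies $L\times\R$ with the open set $O(L)$ of points whose orbit meets $L$.

In Lemma~\ref{l:compact}, we have $O(L_k)=O(L)$ for large $k$. Hence the separating leaves of $\FF_0$ give only finitely many sets $O_i=L_i\times\R$. For the same reason, $\FF_0$ has an open neighbourhood $\UU$, made of foliations transverse to $Y$, such that each separating leaf of each $\FF\in\UU$ lies in some $O_i$. Conversely, a compact leaf of $\FF\in\UU$ contained in $O_i$ is a graph over $L_i$, and so it is separating. Let $E_i(\FF)\subset\R$ be the set of heights of these graphs above a base point of $L_i$. By Lemma~\ref{l:compact} again, $E_i(\FF)$ is compact and depends upper semicontinuously on $\FF\in\UU$.

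For an epimorphism $\alpha\colon\Gamma\to\pi_1(L_i)$, let $\TT_{i,\alpha}(\FF)$ be the set of tails obtained from $\alpha$ and from the compact leaves in $O_i$. Then $\TT(\FF)$ is the union of the countably many sets $\TT_{i,\alpha}(\FF)$. It suffices to show that each of these is at most countable, and locally constant along every path $\FF_\tau$ in $\UU$. Indeed, $\TT$ is then constant along paths in $\UU$, and $\FF_0$ was arbitrary.

Fix $i$, $\alpha$ and $\tau_0$. If $E_i(\FF_{\tau_0})$ is empty, it remains empty for nearby $\tau$. Otherwise, let $J_0$ be its convex hull. The region between the lowest and the highest compact leaf is a foliated interval bundle over $L_i$, or a single leaf. So every path and every homotopy in $L_i$ lifts to the leaves of $\FF_{\tau_0}$ from every height in $J_0$. Finitely many given paths and homotopies then lift to the leaves of $\FF_\tau$ from every height in some open interval $U\supset J_0$, for all $\tau$ near $\tau_0$.

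Apply this to the generators and relations of $\Gamma$, and extend the holonomy maps from a neighbourhood of $J_0$ to $\R$. After shrinking $U$, we get a continuous family $\sigma_\tau$ of local actions of $\Gamma$ on $U$. For $U$ small enough, their common fixed points in $U$ are exactly the points of $E_i(\FF_\tau)$. To see this, lift a finite good cover of $L_i$, joined to the base point by paths. Since $\alpha$ is onto, the finitely many transition loops are homotopic to words in the generators. So the lifts from a common fixed point glue into a compact leaf.

Choose a segment $J\subset U$ containing $J_0$ in its interior. For $\tau$ near $\tau_0$, the set $E_i(\FF_\tau)$ lies in the interior of $J$, and each endpoint of $J$ is moved by a generator independent of $\tau$. Every chain converges to a common fixed point, so $\TT_{i,\alpha}(\FF_\tau)$ is the set of tails of the chains of $\sigma_\tau$ in $J$. This set is at most countable, and it is constant near $\tau_0$ by Lemma~\ref{l:chain}.
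\end{proof}

\subsection{The foliations}\label{ss:foliations}

We first fix a construction of suspensions. Let $B$ be a compact connected manifold. On its universal cover, choose a smooth compactly supported function $\psi\ge0$ with $\sum_{\gamma\in\pi_1(B)}\psi(\gamma x)=1$. Given a smooth action $\rho$ of $\pi_1(B)$ supported in $[0,1]$, consider the graphs of the functions
\[
 x\longmapsto\sum_\gamma\psi(\gamma x)\,\rho(\gamma)(y),\qquad y\in[-1,2].
\]
They project to a foliation of $B\times[-1,2]$ with holonomy conjugate to $\rho$. This \emph{suspension} is transverse to the intervals, is horizontal outside $B\times[0,1]$, and depends continuously on $\rho$.

We also use the relative form of Thurston's existence theorem \cite{Th}: \emph{if every boundary component of a compact manifold has nonzero first real cohomology, then every cooriented hyperplane field tangent to the boundary is homotopic, relative to the boundary, to a smooth foliation.}

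Such a foliation can be made infinitely tangent to the horizontal foliation of a collar, by the Muller--Tsuboi trick \cite{Ts}. Indeed, in the collar it is defined by a form $dy-y\beta_y$, where $\beta_y$ is a smooth family of $1$-forms on the boundary. Reparametrize the collar so that $y=\exp(-e^{1/v})$ near $0$. The foliation is then defined by $dv-v^2e^{-1/v}\beta_y$, and its homotopy class is unchanged.

\begin{proof}[Proof of assertion 2]
The $2$-complex of our presentation of $\Gamma$ has Euler characteristic zero. Since $\dim M\ge5$, it embeds in a coordinate ball of $M$, with codimension at least $3$. Let $W$ be a smooth regular neighbourhood of it, and let $L=\partial W$. Then $L$ is connected, it separates $M$, and $\pi_1(L)=\Gamma$. All relations of $\Gamma$ are trivial in the abelianization, so $H^1(L;\R)\ne0$.

Choose a collar $L\times[-1,2]$ of the boundary in $W$, with coordinate increasing outwards. Since $\chi(W)=0$, the horizontal hyperplane field of the collar extends over $W$. On $W$, cooriented hyperplane fields are maps to a sphere of dimension at least $4$, and $W$ has the homotopy type of a $2$-complex. So this extension is homotopic to $\xi|_W$. By homotopy extension, we may assume that $\xi$ is horizontal on $L\times[-1,2]$.

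Apply Thurston's theorem to the two pieces of $M$ on either side of the collar, and flatten the resulting foliations along the boundary. We get a smooth foliation of $M$, homotopic to $\xi$ and horizontal on $L\times[-1,2]$. Define $\FF_\omega$ by replacing it there with the suspension of $\rho_\omega$. The suspension is transverse to the intervals, so $\FF_\omega$ is still homotopic to $\xi$. The family is continuous, and it is injective because the locks of $\rho_\omega$ determine $\omega$. Finally, $L\times\{0\}$ is a separating leaf whose holonomy is the germ of $\rho_\omega$ at $0$. So $\TT(\FF_\omega)$ contains the tail of $(n_k(\omega))_k$.
\end{proof}

This completes the proof of Proposition~\ref{p:main} and of Theorem~\ref{t:main}.

\section*{More examples}

With one more dimension, the examples can be planted in any given foliation, by an explicit construction which does not use Thurston's theorem. Two foliations are called \emph{concordant} if they are induced on the two ends of $M\times[0,1]$ by one Haefliger structure. Concordant foliations define the same homotopy class of maps to $B\Gamma_1$, and in particular they have the same Godbillon--Vey class.

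\begin{theorem}\label{t:concordant}
Let $\FF$ be a smooth cooriented codimension-one foliation of a closed connected manifold $M$ of dimension at least $6$. There is a Cantor set of smooth foliations, all homotopic and concordant to $\FF$ and equal to $\FF$ outside a tubular neighbourhood of a closed transversal, which meets each deformation class in an at most countable set.
\end{theorem}

\begin{proof}
Take a closed transversal. Going around it twice and perturbing if necessary, we may assume that it has a neighbourhood $D\times S^1$ on which $\FF$ is defined by $d\theta$, where $D$ is a disk of dimension at least $5$. In the interior of $D$, let $W$ be a regular neighbourhood of a finite $2$-complex with fundamental group $G\times G$. Choose a smooth function $h\colon D\to\R$ with $W=\{h\le2\}$, with $h>3$ on $\partial D$, and with no critical value in $[-2,3]$. Identify $h^{-1}([-2,3])$ with $\partial W\times[-2,3]$.

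Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $1$ on $[-1,2]$ and supported in $(-2,3)$. The forms
\[
 \bigl(1-\tau\zeta(h)\bigr)\,d\theta+\tau\zeta(h)\,dh,\qquad 0\le\tau\le1,
\]
are nonsingular. They are integrable because they are pulled back from the cylinder $\R\times S^1$ by $(h,\theta)$. This turbulization joins $\FF$ to a foliation $\FF_*$ which is horizontal on $L\times[-1,2]$, where $L=\partial W\times S^1$. Call $\GG$ the foliation of the cylinder which induces $\FF_*$.

The action $\rho_\omega$ comes from an action of $G\times G$. We view it as an action of $\pi_1(L)=G\times G\times\Z$, and define $\FF_\omega$ by inserting its suspension in $L\times[-1,2]$. Sending all of $X_0$ to a generator of $\Z$ gives an epimorphism $\Gamma\to\pi_1(L)$. As in Subsection~\ref{ss:foliations}, the $\FF_\omega$ form a Cantor set of foliations homotopic to $\FF$, and $\TT(\FF_\omega)$ contains the tail of $(n_k(\omega))_k$.

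For concordance, we use the fact that homotopic maps into a foliated manifold induce concordant Haefliger structures. The foliations $\FF$ and $\FF_*$ are induced by $(h,\theta)$ from two foliations of the cylinder which agree on $(3,\infty)\times S^1$. Pushing $h$ into $(3,\infty)$, relative to a neighbourhood of $\partial D$, shows that they are concordant.

Next, foliate $W\times S^1\times(-\infty,2]$ by the pullback of $\GG$ at heights $\le0$, and by the suspension of $\rho_\omega$ at heights $\ge-1$. Both are horizontal on the overlap. Let $\pi\colon W\to W$ be a smooth map which projects the collar $\partial W\times[-1,2]$ onto $\partial W$. We may take the suspension over $L$ to be the restriction of the one over $W\times S^1$. Then, on $W\times S^1$, the foliation $\FF_\omega$ is induced by $(x,\theta)\mapsto(\pi(x),\theta,h(x))$. Push $h$ into $(1,2]$, relative to a neighbourhood of $\partial W$. The resulting Haefliger structure does not depend on the action. The trivial action gives $\FF_*$, so $\FF_\omega$ is concordant to $\FF_*$.
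\end{proof}

Locks also have a consequence for group actions. The space of smooth actions of $\Z^d$ on the interval is connected \cite{BE}. Our last result shows that this fails badly for general finitely presented groups, even near the trivial action.

\begin{theorem}\label{t:actions}
There is a finitely presented group $G$ such that, for $2\le r\le\infty$, every neighbourhood of the trivial action meets continuum many connected components of $\mathrm{Hom}(G,\Diff^r_+([0,1]))$.
\end{theorem}

\begin{proof}
Take the group $G$ of Subsection~\ref{ss:model}. Extending diffeomorphisms of $[0,1]$ to $\R$, we view actions on $[0,1]$ as local actions on $(0,1)$. Since $s$ fixes $0$ and $1$, a lock based in $[0,1]$ has its span in $(0,1)$. By Lemmas~\ref{l:closed} and~\ref{l:open}, the actions having such a lock of index $n$ form an open and closed set.

For a set $A$ of integers $n\ge10$, juxtapose the actions $\rho_n$, $n\in A$. By \eqref{e:small}, the result is a smooth action, which is arbitrarily close to the trivial one when $\min A$ is large. It has a lock of index $n$ if and only if $n\in A$. Different sets $A$ thus give different connected components.
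\end{proof}

\end{document}
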